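\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\tpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}%
  \noindent{\bf \thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}%
  \noindent{\bf \thesubsection.} {\em #1.} }
\newcommand{\bpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}%
  \noindent{\bf \thesubsection.} {\bf #1.} }
\newcommand{\bpf}{\par\smallskip\noindent {\em Proof. }}
\newcommand{\epf}{\qed\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\cMbar}{\overline{\mathcal{M}}}
\newcommand{\acn}{\operatorname{acn}}
\newcommand{\asn}{\operatorname{asn}}
\newcommand{\afn}{\operatorname{afn}}
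\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ce}{\operatorname{ce}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dsup}{\operatorname{d}}
\newcommand{\et}{\text{\'et}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\pagestyle{plain}
\title{Affine covers of the moduli space of curves, up to a finite map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Looijenga conjectured that $M_g$ is a union of $g-1$ affine open sets.
We prove this up to a finite cover, for every genus and in every positive
characteristic: some finite cover of $M_g$ has an affine morphism to
$\PP^{g-2}$. No finite cover is a union of fewer than $g-1$ affine open
sets, or even has an affine stratification with fewer strata. The proof
combines Keel's theorem that the relative dualizing sheaf is semiample
with a criterion, valid in all characteristics, that produces affine
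morphisms from sections of a relative Jacobian.

We also prove the conjecture of Roth and Vakil that a complex scheme $X$
has the homotopy type of a finite complex of dimension at most
$\dim X+\asn X$, where $\asn X$ is the affine stratification number. The
reason is that $X^{\an}$ is a union of $\asn X+1$ Stein open sets.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Roth and Vakil \cite{rv} measure the distance of a scheme $X$ from being
affine by two numbers. The {\em affine covering number} $\acn X$ is the
least $q$ such that $q+1$ affine open sets cover $X$. The {\em affine
stratification number} $\asn X$ is the least $q$ for which there are
closed subsets $X=X_0\supseteq\dots\supseteq X_{q+1}=\emptyset$ with every
$X_j\setminus X_{j+1}$ affine \cite[Theorem~3.1]{rv}. They show that
$\asn X\le\acn X$, and that $\asn X$ bounds the cohomology of
quasicoherent and \'etale sheaves. They conjecture that it also bounds the
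homotopy type. Their motivation is Looijenga's conjecture
\cite[Conjecture~5.3]{rv} that
\[
\acn M_g\le g-2,\qquad \acn M_{g,n}\le g-1\quad(n\ge1).
\]
(Schemes are separated and of finite type over a field $k$, which is
algebraically closed unless we say otherwise. A {\em finite cover} is a
finite surjective morphism, and $M_{g,n}$ is the coarse moduli space.)

The cohomological consequences of such bounds descend along finite covers
(Proposition~\ref{descent}). This suggests a third invariant.

\epoint{Definition} The {\em affine fibration number} $\afn X$ is the
least $q$ such that some finite cover $X'$ of $X$ has an affine morphism
$X'\to\PP^q$. It is $\infty$ if there is no such $q$.

\smallskip
The preimages of the standard charts of $\PP^q$ are affine, so such a
cover has $\asn X'\le\acn X'\le q$. Our main result is that Looijenga's
conjecture holds on a finite cover in positive characteristic, and that it
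is sharp there.

\tpoint{Theorem}\label{main}{\em Let $k$ be any field of characteristic
$p>0$, and let $g\ge2$.
\begin{enumerate}
\item[(a)] There is a finite cover $M'\to M_g$ with an affine morphism
$M'\to\PP^{g-2}$. In particular $M'$ is a union of $g-1$ affine open sets.
\item[(b)] For $n\ge1$, some finite cover of $M_{g,n}$ has an affine
morphism to $\PP^{g-1}$.
\item[(c)] Every finite cover of $M_g$ has $\asn\ge g-2$. Hence
$\afn M_g=g-2$, and $\acn M'=\asn M'=g-2$ for the cover in (a).
\end{enumerate}}

Corollary~\ref{partial} gives the resulting vanishing theorems for $M_g$
and for the partial compactifications considered in \cite{rv}.

Our second result concerns arbitrary complex schemes. Part (c) is
\cite[Conjecture~4.21]{rv}. Part (a) says that, analytically, an affine
stratification is as good as an affine cover.

\tpoint{Theorem}\label{stein}{\em Let $X$ be a scheme over $\C$, and let
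$q=\asn X$.
\begin{enumerate}
\item[(a)] $X^{\an}$ is a union of $q+1$ Stein open sets.
\item[(b)] Coherent analytic sheaves on $X^{\an}$ have no cohomology in
degrees above $q$.
\item[(c)] $X^{\an}$ has the homotopy type of a finite complex of
dimension at most $\dim X+q$.
\end{enumerate}}

We fall short of Looijenga's conjecture itself in two ways. We do not
descend the affine cover from $M'$ to $M_g$, and we do not prove
Theorem~\ref{main} in characteristic zero. Remark~\ref{charzero} locates
the second difficulty.

Section~\ref{basic} collects formal properties of $\afn$. In
Section~\ref{jac} we prove the criterion behind Theorem~\ref{main}: if a
line bundle $\xi$ of degree zero on a projective family of genus $g$
curves has $\pair\xi\xi^{-1}$ ample, then the locus of smooth curves has
$\afn\le g$. Section~\ref{top} treats topological consequences and proves
Theorem~\ref{stein}. In Section~\ref{moduli} we construct such a $\xi$ on
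a family with two freely moving points. These points lower the bound from
$g$ to $g-2$.

\epoint{Earlier work} Over $\C$, Looijenga's conjecture is known for
$g\le5$, by Fontanari and Pascolutti \cite{fp}; see \cite{fl} for affine
stratifications in that range. For general $g$, Diaz \cite{diaz} and
Looijenga \cite{l1} found stratifications of the expected length, on $M_g$
or on an auxiliary space, whose strata are quasi-affine. The strata of the
related Weierstrass flag are usually not affine \cite{am}. Mondello
\cite{m2} bounded the Dolbeault cohomological dimension of $M_g$ by $2g-2$.
Looijenga's preprint \cite{l2} announces the expected bound for
constructible sheaves over $\C$, and lists the covering conjecture as open.
The lower bound in Theorem~\ref{main}(c) is a specialization of a theorem
of Fullarton and Putman \cite{fup}.

The idea of cutting $M_{g,n}$ by a linear equivalence among the marked
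points is that of \cite{diaz,l1}. Its analytic counterpart is the foliation
of Grushevsky and Krichever \cite{gk}. The use of multiplication by a large
integer on an abelian scheme is borrowed from the theory of heights, as in
\cite{dgh}. The essential input in characteristic $p$ is Keel's theorem
\cite{keel}.

As for Theorem~\ref{stein}, a bound on the dimension of a CW model, without
finiteness, is stated in \cite[Proposition~0.2]{m1} with a reference to
\cite{rv}. It is derived in \cite{l2} from a vanishing theorem and Wall's
criterion, outside low dimensions. We also use Wall's results. The
additional ingredient is Siu's Stein neighborhood theorem \cite{siu}.

\section{Basic properties of the affine fibration number}\label{basic}

\tpoint{Lemma}\label{formal}{\em
\begin{enumerate}
\item[(a)] If $X\to Y$ is affine, then $\afn X\le\afn Y$.
\item[(b)] If $X\to Y$ is a finite cover, then $\afn X=\afn Y$.
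\item[(c)] $\afn(X\times Y)\le\afn X+\afn Y$.
\end{enumerate}}

\bpf For (a), pull back a cover of $Y$. For (b), use (a), and note that a
finite cover of $X$ is one of $Y$. For (c), choose a finite morphism
$\PP^a\times\PP^b\to\PP^{a+b}$. \epf

We will repeatedly cut down fibers by hypersurfaces. The following lemma
is a variant of one of Kresch and Vistoli \cite[Lemma~3.1]{kv}.

\tpoint{Lemma}\label{cut}{\em Let $f_i:A\to T_i$ be finitely many proper
morphisms with fibers of dimension at most $d$. Let $\phi:A\to\PP^r$ be a
morphism that is finite on each of these fibers. If $H_1,\dots,H_d$ are
general hypersurfaces of large degree, then
$\phi^{-1}(H_1\cap\dots\cap H_d)$ is finite over each $T_i$, and meets
every fiber of dimension $d$.}

\bpf Suppose $d\ge1$, and consider one morphism $f:A\to T$. The pairs
$(t,H)$, with $H$ of degree $e$, for which $f^{-1}(t)\cap\phi^{-1}H$ has
dimension $d$ form a closed subset of $T\times|\oh(e)|$. A subvariety of
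$\PP^r$ of positive dimension imposes at least $e+1$ conditions on forms of
degree $e$. So over each $t$ this subset has codimension at least $e+1$. If
$e\ge\dim T$, it therefore does not dominate $|\oh(e)|$, and a general $H$
lowers the bound on the fiber dimension by one. Repeat this $d$ times. The
last assertion holds because $d$ hypersurfaces meet every projective
variety of dimension $d$. \epf

\tpoint{Proposition}\label{fibers}{\em If $Y\to X$ is proper and
surjective, and every fiber has dimension $d$, then
$\afn X\le\afn Y-d$.}

\bpf Let $Y'\to Y$ be a finite cover with an affine morphism
$F:Y'\to\PP^q$. The fibers of $Y'\to X$ are complete of dimension $d$, so
$F$ is finite on them. In particular $d\le q$. By Lemma~\ref{cut}, there is
a complete intersection $T\subseteq\PP^q$ of dimension $q-d$ such that
$F^{-1}(T)\to X$ is a finite cover. Compose the affine morphism
$F^{-1}(T)\to T$ with a finite morphism $T\to\PP^{q-d}$. \epf

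\section{Affine morphisms from relative Jacobians}\label{jac}

In this section the characteristic is arbitrary and $g\ge2$.

\epoint{Notation}\label{notation}A {\em semistable curve} is a connected
projective nodal curve whose dualizing sheaf $\omega$ is nef. A family
$\cD\to Y$ of semistable curves of genus $g$ gives, by stabilization, a
morphism from $Y$ to the stack $\cMbar_g$. We write $\delta$ for the
pullback of the boundary line bundle, and also for its canonical section.
Suppose that $Y=\Spec k[[t]]$ and that the generic fiber is smooth. Then
the minimal resolution of $\cD$ is the minimal regular model of the generic
fiber, and the order of $\delta$ is the number of nodes in the special
fiber of that model.

For line bundles $\eta,\eta'$ on $\cD$, let $\pair\eta{\eta'}$ be their
Deligne pairing, a line bundle on $Y$ (see \cite[\S6]{del} or
\cite[Chapter~XIII, \S5]{acg}). It is symmetric and bilinear, and commutes
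with base change. If $z$ is a section in the smooth locus, then
$\pair{\oh(z)}\eta=z^*\eta$. Suppose that $\eta$ has degree zero on the
fibers. Then scalar automorphisms of $\eta$ act trivially on
$\pair\eta\eta$, so $\pair\eta\eta$ is canonically unchanged when $\eta$ is
twisted by a line bundle from $Y$.

Let $Y[n]$ be the fiber product over $\cMbar_g$ of $Y$ with Hassett's stack
of $n$-pointed stable curves with all weights $1/n$ \cite{has}. It is a
projective $Y$-scheme. It carries a family of semistable curves with $n$
sections, which lie in the smooth locus and may meet. These curves differ
from their stabilizations only by chains of rational curves inserted at
nodes. Over the locus of smooth curves, $Y[n]$ is the $n$-fold fiber power
of $\cD$.

\tpoint{Theorem}\label{criterion}{\em Let $\cD\to Y$ be a family of
semistable curves of genus $g$ over a projective scheme, and let
$X\subseteq Y$ be the open set where the fibers are smooth. Suppose that
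$\xi$ is a line bundle on $\cD$, of total degree zero on the fibers, such
that $L=\pair\xi\xi^{-1}$ is ample. Then $\afn X\le g$.}

\smallskip
We will sweep out the relative Jacobian by a family of multisections
parametrized by $\PP^g$, and intersect this family with the section given
by $\xi^m$. On the intersection, $L^{m^2}$ is isomorphic to a line bundle
that does not depend on $m$. For large $m$, this isomorphism becomes a
section of a relatively ample bundle that vanishes exactly on the boundary.
The control at the boundary comes from the next lemma, a form of the local
Hodge index theorem (compare \cite{fal}).

\tpoint{Lemma}\label{local}{\em Let $\cC\to\Spec k[[t]]$ be a regular
semistable curve with smooth generic fiber, and let $\nu$ be the number of
nodes of the special fiber. Let $\eta,\eta'$ be line bundles on $\cC$ of
total degree zero, with a given isomorphism on the generic fiber. Suppose
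that the positive degrees of $\eta'$ on the components of the special fiber
add up to at most $n$. Then the induced rational section of
$\pair\eta\eta^{-1}\otimes\pair{\eta'}{\eta'}$ has order at least
$-n^2\nu$.}

\bpf Write $\eta=\eta'(U)$, where $U=\sum u_vC_v$ is supported on the
special fiber. The order in question is $-2\,\eta'\cdot U-U^2$. We have
\[
E:=-U^2=\sum(u_v-u_w)^2,
\]
summed over the nodes, where $C_v$ and $C_w$ are the components through the
node. The dual graph is connected, so Cauchy--Schwarz along a path gives
$\max u_v-\min u_v\le\sqrt{\nu E}$. The degrees of $\eta'$ add up to zero,
so $|\eta'\cdot U|\le n\sqrt{\nu E}$. Hence the order is at least
$E-2n\sqrt{\nu E}\ge-n^2\nu$. \epf

\epoint{Proof of Theorem~\ref{criterion}} Let $C\to X$ be the restriction
of $\cD$, and let $J\to X$ be its Jacobian. Put $n=2g-1$. On the family
over $Y[n+1]$, with sections $q_0,\dots,q_n$, let
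\[
\xi_0=\oh(q_1+\dots+q_n-nq_0).
\]

\smallskip\noindent{\em Step 1: a family of multisections.} The bundle
$\xi_0$ defines a proper morphism $C^{n+1}\to J$, where $C^{n+1}$ is the
fiber power over $X$. By Riemann--Roch it is surjective, and every fiber
has dimension $(n-g)+1$. Apply Lemma~\ref{cut}, with $\phi$ an embedding in
projective space. We get a closed subscheme $J'\subseteq C^{n+1}$ that is a
finite cover of $J$.

The two projections of $J'\times\PP^g$, to $J'$ and to $X\times\PP^g$, are
proper with fibers of dimension $g$. By Lemma~\ref{cut} again, there is a
closed subscheme $Z\subseteq J'\times\PP^g$ such that
\[
Z\to J\ \text{ is a finite cover},\qquad
f:Z\to X\times\PP^g\ \text{ is finite}.
\]

\smallskip\noindent{\em Step 2: a compactification of $Z$.} Let $N_0$ be
the line bundle $\pair{\xi_0}{\xi_0}$ on $Y[n+1]$, and use the same name
for its pullbacks. Since $f$ is finite, $Z$ is a closed subscheme of
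$\PP(f_*N_0)$, and $\oh(1)$ restricts to $N_0$. Extend $f_*N_0$ to a
coherent sheaf on $Y\times\PP^g$, and let $\overline Z$ be the closure of
$Z$ in its projectivization. Then $\overline Z$ is projective over
$Y\times\PP^g$, its part over $X$ is $Z$, and $N=\oh(1)$ is a relatively
ample extension of $N_0|_Z$.

Let $\widehat Z$ be the closure of $Z$ in $\overline Z\times_YY[n+1]$. On
$\widehat Z$, the bundles $N_0$ and $N$ are identified where $\delta\ne0$.
So there is an integer $c\ge0$ such that $\delta^c$ times this
identification extends to a morphism
\begin{equation}\label{compare}
N_0\longrightarrow N\otimes\delta^{c}\quad\text{on }\widehat Z.
\end{equation}
Put $c'=c+n^2+1$. Since $L$ is ample on $Y$, we can choose $m$ so large
that
\[
B=L^{m^2}\otimes N\otimes\delta^{c'}
\]
is ample on $\overline Z$ relative to $\PP^g$.

\smallskip\noindent{\em Step 3: the cover.} The bundle $\xi^m$ defines a
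section of $J\to X$. Let $X_m\subseteq Z$ be the preimage of this section.
It is closed in $Z$, and is a finite cover of $X$. Let $\overline X'$ be the
normalization of the reduced closure of $X_m$ in $\overline Z$, and let
$X'\subseteq\overline X'$ be the part over $X$. Then $X'$ is dense in
$\overline X'$, and $X'\to X$ is a finite cover. We claim that
$X'\to\PP^g$ is affine.

On the pullback of $C$ to $X'$, the bundles $\xi^m$ and $\xi_0$ differ by a
line bundle from $X'$. By \ref{notation}, this gives a canonical nowhere
vanishing section $s_0$ of
\[
\pair{\xi^m}{\xi^m}^{-1}\otimes\pair{\xi_0}{\xi_0}=L^{m^2}\otimes N_0
\]
on $X'$. View $s=s_0\,\delta^{c'}$ as a rational section of $B$ on
$\overline X'$.

Let $\gamma:\Spec k[[t]]\to\overline X'$ send the generic point into $X'$
and the closed point to the boundary. Let $\nu>0$ be the order of $\delta$
along $\gamma$. By properness, the induced arc in $\overline Z$ lifts to
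$\widehat Z$. The minimal regular model of the generic curve dominates both
the pullback of $\cD$ and the pullback of the family over $Y[n+1]$. Pulling
$\xi$ and $\xi_0$ back to this model does not change their Deligne
pairings. The positive degrees of $\xi_0$ add up to at most $n$. So by
Lemma~\ref{local}, $s_0$ has order at least $-n^2\nu$ as a section of
$L^{m^2}\otimes N_0$. By \eqref{compare}, the order of $s$ along $\gamma$
is at least
\[
(-n^2-c+c')\nu=\nu>0 .
\]

The boundary $\overline X'\setminus X'$ is the support of the Cartier
divisor $\delta$. Take $\gamma$ transverse to one of its components at a
general point. We find that $s$ has positive order along that component.
Since $\overline X'$ is normal, $s$ is a regular section of $B$, and its
nonvanishing locus is exactly $X'$. Finally, $\overline X'$ is projective
over $\PP^g$ and $B$ is relatively ample. So $X'\to\PP^g$ is affine. \epf

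\section{Topological consequences}\label{top}

\bpoint{Quasicoherent and \'etale sheaves} Let $\cd X$ be the cohomological
dimension of $X$ for quasicoherent sheaves. For a torsion \'etale sheaf
$\sF$, let $\dsup(\sF)$ be the dimension of its support, as in
\cite[4.15]{rv}. Following \cite{l2}, define the {\em cohomological excess}
$\ce X$ to be the least $q$ such that $H^i_{\et}(X,\sF)=0$ for all such
$\sF$ and all $i>\dsup(\sF)+q$. By \cite[Proposition~4.12 and
Lemma~4.18]{rv}, both $\cd X$ and $\ce X$ are at most $\asn X$. These bounds
descend along finite covers; for $\ce$, compare
\cite[Proposition~1.3]{l2}.

\tpoint{Proposition}\label{descent}{\em If $\pi:X'\to X$ is a finite cover,
then $\cd X$ and $\ce X$ are at most $\asn X'$. In particular, both are at
most $\afn X$.}

\bpf Let $q=\asn X'$. We have $\cd X=\cd X'\le q$ by
\cite[Proposition~1.1]{har}.

For $\ce$, it suffices to treat constructible $\sF$ with $\dsup(\sF)\le d$.
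We use induction on $d$ and, for fixed $d$, descending induction on
$i>d+q$. Replacing $X$ by the closure of the support, we may assume that
$\dim X\le d$. Choose a dense open $j:V\to X$ over which $\pi$ is, on
reduced schemes, a universal homeomorphism followed by a finite \'etale
cover. Put $\sF_0=j_!j^*\sF$. Summing over sheets gives a surjection
$\pi_*\pi^*\sF_0\to\sF_0$. The source has no $H^i$, because $\ce X'\le q$.
The kernel has no $H^{i+1}$, by descending induction. So
$H^i_{\et}(X,\sF_0)=0$. The quotient $\sF/\sF_0$ has support of dimension
less than $d$, so $H^i_{\et}(X,\sF)=0$. \epf

\tpoint{Lemma}\label{step}{\em Let $Z\subseteq X$ be closed, and suppose
that the inclusion of $U=X\setminus Z$ is affine. Then
$\cd X\le\max(\cd U,\cd Z+1)$, and likewise for $\ce$.}

\bpf The local cohomology sheaves $\mathcal H^j_Z$ of a quasicoherent sheaf
vanish for $j\ge2$. Those of a torsion sheaf $\sF$ have support of
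dimension at most $\dsup(\sF)-j+1$. These are \cite[Corollary~2.7(a) and
Proposition~4.17]{rv}, whose proofs use only that the inclusion is affine.
The lemma follows from the local-to-global spectral sequence and the
excision sequence. \epf

\bpoint{Analytic sheaves and homotopy type} We now work over $\C$, and use
three known results.
\begin{itemize}
\item A closed Stein subvariety of a complex space has a Stein open
neighborhood (Siu \cite{siu}).
\item A Stein space of dimension $d$ has the homotopy type of a CW complex
of dimension at most $d$. For an affine variety the complex can be taken
finite (Hamm \cite{hamm}, Karchyauskas \cite{kar}).
\item Suppose that a connected space is homotopy equivalent to a finite
complex, and also to a complex of dimension at most $e$, where $e\ge3$.
Then it is homotopy equivalent to a finite complex of dimension at most $e$
(Wall \cite[Theorems~E and~F]{wall}).
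\end{itemize}

\epoint{Proof of Theorem~\ref{stein}} Choose closed subsets
$X=X_0\supseteq\dots\supseteq X_{q+1}=\emptyset$ with affine differences.
Each $X_j\setminus X_{j+1}$ is a closed Stein subvariety of
$(X\setminus X_{j+1})^{\an}$, so it has a Stein open neighborhood $U_j$.
These $q+1$ sets cover $X^{\an}$, which proves (a). Since $X$ is separated,
each intersection $U_I=\bigcap_{j\in I}U_j$ is Stein. Part (b) follows by
computing \v Cech cohomology.

Let $d=\dim X$. The space $X^{\an}$ is homotopy equivalent to the homotopy
colimit of the $U_I$ \cite{segal}. This is built by attaching the spaces
$U_I\times\Delta^{|I|-1}$ along $U_I\times\partial\Delta^{|I|-1}$, and
$|I|-1\le q$. So $X^{\an}$ is homotopy equivalent to a CW complex of
dimension at most $d+q$.

It is also homotopy equivalent to a finite complex of dimension at most
$2d$. To see this, triangulate a compactification of $X$ so that the
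boundary is a subcomplex \cite{loj}. The complement of that subcomplex
deformation retracts onto a subcomplex of the barycentric subdivision.

If $d+q\ge3$, apply Wall's theorem to each connected component. If
$d+q\le2$, then since $q\le d$ \cite[Proposition~4.2]{rv}, either $q=0$ or
$d=q=1$. In the first case $X$ is affine. In the second, the finite complex
just constructed has dimension at most $2=d+q$. \epf

\section{Applications to moduli spaces of curves}\label{moduli}

In this section $k$ has characteristic $p>0$, and $g\ge2$. Fix a normal
projective variety $S$ and a family of stable curves $\pi:\cC\to S$ such
that $S\to\Mbar_g$ is a finite cover \cite[Proposition~2.7]{kol}. We need
two facts about the relative dualizing sheaf $\omega$.
\begin{itemize}
\item $\omega$ is semiample on $\cC$, and in particular nef (Keel
\cite[Theorem~0.4]{keel}).
\item The class $\kappa=\pair\omega\omega=12\lambda-\delta$ is ample on $S$
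(Mumford \cite[Corollary~5.18]{mum}).
\end{itemize}
Both persist when $S$ is replaced by a finite cover. From now on we write
classes of line bundles additively.

\tpoint{Lemma}\label{W}{\em After replacing $S$ by a finite cover, there
are an integer $N>0$ and sections $z_3,\dots,z_n$ of $\pi$, lying in the
smooth locus, such that $W=z_3+\dots+z_n$ is the divisor of a section of
$\omega^{\otimes N}$.}

\bpf A power of $\omega$ defines a morphism $\phi:\cC\to\PP^r$ that is
finite on the fibers of $\pi$. On the locus $\Sigma$ of nodes, the residue
trivializes $\omega^{\otimes2}$, so $\phi(\Sigma)$ is finite. By
Lemma~\ref{cut}, the preimage $W$ of a general hypersurface of large degree
is finite over $S$ and disjoint from $\Sigma$. It is thus a relative
effective Cartier divisor in the smooth locus. After base change along
$W\to S$ it contains a section. Subtract this section and repeat. At the
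end, replace the base by the normalization of a dominant component. \epf

\epoint{The family and the line bundle} Let $Y=S[2]$, with its family
$\cD\to Y$ and two sections $z_1,z_2$. The contraction
$\cD\to\cC\times_SY$ pulls $\omega$ back to $\omega$, and is an isomorphism
over the smooth locus of $\pi$. So the sections $z_3,\dots,z_n$ lift to
$\cD$, and their sum $W$ is still the divisor of a section of
$\omega^{\otimes N}$. Put
\[
\psi_i=z_i^*\omega,\qquad \Delta=z_1^*\oh(z_2).
\]
The classes $\psi_i$ are nef. Pairing $W$ with $\omega$ gives
\begin{equation}\label{sum}
\psi_3+\dots+\psi_n=N\kappa .
\end{equation}

The class $\omega+\frac12\pi^*\kappa$ is ample on $\cC$, since $\omega$ is
nef and $\pi$-ample and $\kappa$ is ample. So $\psi_1+\psi_2+\kappa$ is the
pullback of an ample class under $Y\to\cC\times_S\cC$. This morphism has
positive-dimensional fibers only where the two points lie at the same node.
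Such a fiber is an irreducible curve, parametrizing the relative position
of $z_1$ and $z_2$ on the inserted chain. The two sections meet over just
one point of it, so $\Delta$ has positive degree there. Hence, for some
integer $b\ge1$, the class
\[
A=b(\psi_1+\psi_2+\kappa)+\Delta
\]
is ample on $Y$.

We give the sections rapidly decreasing weights, all positive except the
first. Put
\[
t=4(N+n)+1,\qquad a_j=t^{\,n-j}\ \ (2\le j\le n),\qquad
a_1=-(a_2+\dots+a_n),
\]
and let $\xi=\oh(a_1z_1+\dots+a_nz_n)$. It has total degree zero.

\tpoint{Proposition}\label{ample}{\em The class $L=-\pair\xi\xi$ is ample
on $Y$.}

\bpf We show that $2bn\,L-A$ is nef. Let $\Gamma\to Y$ be a morphism from
a smooth connected projective curve, and pull everything back to $\Gamma$.
For sections $s,s'$ in the smooth locus, put $s\cdot s'=\deg s^*\oh(s')$
and $\psi(s)=\deg s^*\omega\ge0$. Then $s\cdot s=-\psi(s)$, and
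$s\cdot s'\ge0$ if $s\ne s'$.

Some of the $z_i$ may coincide over $\Gamma$. List the distinct ones as
$s_0=z_1,s_1,\dots,s_r$, in order of first appearance. Let $i_c$ be the
least index with $z_{i_c}=s_c$, and let $b_c$ be the sum of the $a_i$ with
$z_i=s_c$. If $r=0$, then $N\psi(s_0)=s_0\cdot W=-(n-2)\psi(s_0)$. So
$\psi(s_0)=0$, and both $L$ and $A$ have degree zero on $\Gamma$, by
\eqref{sum}.

Now assume $r\ge1$. For $c\ge1$ we have $b_c\ge a_{i_c}\ge1$, and
$b_0=-(b_1+\dots+b_r)\le-1$. Moreover,
\begin{equation}\label{weights}
\sum_{c'>c}b_{c'}\le\sum_{j>i_c}a_j\le\frac{b_c}{t-1}\qquad(c\ge1).
\end{equation}
If $1\le c<c'$, then $i_{c'}\ge3$, so $s_{c'}$ occurs in $W$. The section
$s_c$ occurs in $W$ with multiplicity at most $n$. Therefore
$N\psi(s_c)=s_c\cdot W\ge s_c\cdot s_{c'}-n\psi(s_c)$, that is,
\begin{equation}\label{collide}
s_c\cdot s_{c'}\le(N+n)\,\psi(s_c)\qquad(1\le c<c').
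\end{equation}

Expanding the Deligne pairing gives
\[
L\cdot\Gamma=\sum_{c\ge0}b_c^2\,\psi(s_c)
+2|b_0|\sum_{c\ge1}b_c\;s_0\cdot s_c
-2\!\!\sum_{1\le c<c'}\!\!b_cb_{c'}\;s_c\cdot s_{c'} .
\]
By \eqref{weights} and \eqref{collide}, the term being subtracted is at
most
\[
\frac{2(N+n)}{t-1}\sum_{c\ge1}b_c^2\,\psi(s_c)
=\frac12\sum_{c\ge1}b_c^2\,\psi(s_c).
\]
Hence
\[
L\cdot\Gamma\ \ge\ \frac12\sum_{c\ge0}\psi(s_c)+\sum_{c\ge1}s_0\cdot s_c .
\]
On the other hand, \eqref{sum} gives
\[
(\psi_1+\psi_2+\kappa)\cdot\Gamma\le\sum_{i=1}^n\psi_i\cdot\Gamma
\le n\sum_{c\ge0}\psi(s_c).
\]
The degree $\Delta\cdot\Gamma$ equals either $s_0\cdot s_1$ or
$-\psi(s_0)$, so it is at most $\sum_{c\ge1}s_0\cdot s_c$. Together these
give $A\cdot\Gamma\le2bn\,L\cdot\Gamma$. \epf

\epoint{Proof of Theorem~\ref{main}} First suppose that $k$ is
algebraically closed. Let $X\subset Y$ be the locus of smooth curves. By
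Proposition~\ref{ample} and Theorem~\ref{criterion}, $\afn X\le g$.

Now $X$ is the part of $\cC\times_S\cC$ lying over $M_g$. So $X\to M_g$ is
proper and surjective, with all fibers of dimension $2$. Similarly, the
first point defines a proper surjection $X\to M_{g,1}$ with all fibers of
dimension $1$. By Proposition~\ref{fibers},
\[
\afn M_g\le g-2,\qquad\afn M_{g,1}\le g-1.
\]
The forgetful morphisms from the other pointed moduli spaces to $M_{g,1}$
are affine. So (a) and (b) follow, using Lemma~\ref{formal}(a).

For (c), choose $m\ge3$ prime to $p$ and a prime $\ell\ne p$. Let $M_g(m)$
be the moduli scheme of curves with level $m$ structure. Fullarton and
Putman \cite[Theorem~A]{fup} show that over $\C$ it has nonzero rational
cohomology in degree $4g-5$. It therefore has nonzero cohomology with
coefficients in $\Z/\ell$ in that degree. The stack $\mathcal M_g$ is the
complement of a relative normal crossings divisor in a smooth proper stack
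over $\Z$. Over $\Z[1/m]$, the scheme $M_g(m)$ is a finite \'etale cover of
it, tamely ramified along the boundary. So its cohomology with coefficients
in $\Z/\ell$ is the same in characteristic $p$ as in characteristic zero
\cite[Th.\ finitude, Appendice]{sga}. Pushing $\Z/\ell$ forward to $M_g$, we
find that
\[
\ce M_g\ge(4g-5)-(3g-3)=g-2.
\]
Part (c) now follows from Proposition~\ref{descent}.

Finally, let $k$ be arbitrary. The covers constructed over
$\overline{\mathbb F}_p$ are defined over a finite field. They can thus be
regarded as finite covers over $\mathbb F_p$, with affine morphisms to
projective space over $\mathbb F_p$. Base change to $k$ gives (a) and (b).
Part (c) follows by passing to $\overline k$, which does not increase
$\asn$. \epf

Let $\Mbar_{g,n}^{\le r}$ be the open set of stable curves with at most $r$
components of geometric genus zero. The following bounds are the ones
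predicted by \cite[Conjecture~5.4 and Proposition~5.7]{rv}.

\tpoint{Corollary}\label{partial}{\em Over an algebraically closed field of
positive characteristic, $\cd$ and $\ce$ are at most $g-2$ for $M_g$
$(g\ge2)$, and at most $g-1+r$ for $\Mbar_{g,n}^{\le r}$ $(g,n\ge1)$.}

\bpf The first statement follows from Theorem~\ref{main} and
Proposition~\ref{descent}.

For the second, let $Z_e\subseteq\Mbar_{g,n}^{\le r}$ be the closed set of
curves with at least $e$ nodes. Each component of $Z_e\setminus Z_{e+1}$ is
finitely covered by a product $\prod_vM_{g_v,n_v}$. Here all $n_v\ge1$,
$\sum_v(g_v-1)=g-1-e$, and at most $r$ of the $g_v$ are zero. The factors
of genus $0$ and $1$ are affine. So Theorem~\ref{main}(b) and
Lemma~\ref{formal} give
\[
\afn(Z_e\setminus Z_{e+1})\le g-1+r-e .
\]
The inclusion $Z_e\setminus Z_{e+1}\to Z_e$ is affine. Indeed, on the finite
cover of $Z_e$ given by the gluing maps, it pulls back to the complement of
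a Cartier divisor, and affineness descends along finite covers by
Chevalley's theorem. Proposition~\ref{descent}, Lemma~\ref{step} and
descending induction on $e$ now show that $\cd$ and $\ce$ of a nonempty
$Z_e$ are at most $g-1+r-e$. Take $e=0$. \epf

\epoint{Remark: characteristic zero}\label{charzero}Theorem~\ref{criterion}
holds in characteristic zero, and Proposition~\ref{ample} needs only the
divisor $W$ and the positivity of $\omega$ and $\kappa$. The step that
fails is Lemma~\ref{W}, since $\omega$ is not semiample in characteristic
zero \cite[Theorem~0.4]{keel}. One can still take $W$ in
$|N\omega+\pi^*H|$, for a sufficiently ample class $H$ on $S$. But then the
right side of \eqref{collide} acquires the extra term $H\cdot\Gamma$, which
our choice of weights does not absorb.

\begin{thebibliography}{SGA4$\frac12$}

\bibitem[ACG]{acg} E. Arbarello, M. Cornalba and P. Griffiths,
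{\em Geometry of Algebraic Curves II}, Springer, 2011.

\bibitem[AM]{am} E. Arbarello and G. Mondello, {\em Two remarks on the
Weierstrass flag}, Contemp. Math. {\bf 564} (2012).

\bibitem[De]{del} P. Deligne, {\em Le d\'eterminant de la cohomologie},
Contemp. Math. {\bf 67} (1987), 93--177.

\bibitem[Di]{diaz} S. Diaz, {\em A bound on the dimensions of complete
subvarieties of $\mathcal M_g$}, Duke Math. J. {\bf 51} (1984), 405--408.

\bibitem[DGH]{dgh} V. Dimitrov, Z. Gao and P. Habegger, {\em Uniformity in
Mordell--Lang for curves}, Ann. of Math. {\bf 194} (2021), 237--298.

\bibitem[Fa]{fal} G. Faltings, {\em Calculus on arithmetic surfaces},
Ann. of Math. {\bf 119} (1984), 387--424.

\bibitem[FL]{fl} C. Fontanari and E. Looijenga, {\em A perfect
stratification of $\mathcal M_g$ for $g\le5$}, Geom. Dedicata {\bf 136}
(2008).

\bibitem[FP]{fp} C. Fontanari and S. Pascolutti, {\em An affine open
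covering of $\mathcal M_g$ for $g\le5$}, arXiv:1103.2646.

\bibitem[FuP]{fup} N. Fullarton and A. Putman, {\em The high-dimensional
cohomology of the moduli space of curves with level structures},
J. Eur. Math. Soc. {\bf 22} (2020); arXiv:1610.03768.

\bibitem[GK]{gk} S. Grushevsky and I. Krichever, {\em The universal Whitham
hierarchy and the geometry of the moduli space of pointed Riemann
surfaces}, Surv. Differ. Geom. {\bf 14} (2009), 111--129.

\bibitem[Ham]{hamm} H. Hamm, {\em Zum Homotopietyp Steinscher R\"aume},
J. Reine Angew. Math. {\bf 338} (1983), 121--135; {\em Zum Homotopietyp
$q$-vollst\"andiger R\"aume}, ibid. {\bf 364} (1986), 1--9.

\bibitem[Har]{har} R. Hartshorne, {\em Cohomological dimension of algebraic
varieties}, Ann. of Math. {\bf 88} (1968), 403--450.

\bibitem[Has]{has} B. Hassett, {\em Moduli spaces of weighted pointed
stable curves}, Adv. Math. {\bf 173} (2003), 316--352.

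\bibitem[Ka]{kar} K. Karchyauskas, {\em A generalized Lefschetz theorem},
Funct. Anal. Appl. {\bf 11} (1977).

\bibitem[Ke]{keel} S. Keel, {\em Basepoint freeness for nef and big line
bundles in positive characteristic}, Ann. of Math. {\bf 149} (1999),
253--286.

\bibitem[Ko]{kol} J. Koll\'ar, {\em Projectivity of complete moduli},
J. Differential Geom. {\bf 32} (1990), 235--268.

\bibitem[KV]{kv} A. Kresch and A. Vistoli, {\em On coverings of
Deligne--Mumford stacks and surjectivity of the Brauer map},
Bull. London Math. Soc. {\bf 36} (2004), 188--192.

\bibitem[{\L}o]{loj} S. {\L}ojasiewicz, {\em Triangulation of semi-analytic
sets}, Ann. Scuola Norm. Sup. Pisa {\bf 18} (1964), 449--474.

\bibitem[L1]{l1} E. Looijenga, {\em On the tautological ring of
$\mathcal M_g$}, Invent. Math. {\bf 121} (1995), 411--419.

\bibitem[L2]{l2} E. Looijenga, {\em Cohomological amplitude for
constructible sheaves on moduli spaces of curves}, arXiv:1203.4548.

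\bibitem[M1]{m1} G. Mondello, {\em A remark on the homotopical dimension of
some moduli spaces of stable Riemann surfaces}, arXiv:math/0602111.

\bibitem[M2]{m2} G. Mondello, {\em On the cohomological dimension of the
moduli space of Riemann surfaces}, Duke Math. J. {\bf 166} (2017);
arXiv:1405.2608.

\bibitem[Mu]{mum} D. Mumford, {\em Stability of projective varieties},
Enseign. Math. {\bf 23} (1977), 39--110.

\bibitem[RV]{rv} M. Roth and R. Vakil, {\em The affine stratification
number and the moduli space of curves}, CRM Proc. Lecture Notes {\bf 38}
(2004); arXiv:math/0406384.

\bibitem[Se]{segal} G. Segal, {\em Classifying spaces and spectral
sequences}, Publ. Math. IH\'ES {\bf 34} (1968), 105--112.

\bibitem[SGA4$\frac12$]{sga} P. Deligne et al., {\em Cohomologie \'etale},
Lecture Notes in Math. {\bf 569}, Springer, 1977.

\bibitem[Si]{siu} Y.-T. Siu, {\em Every Stein subvariety admits a Stein
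neighborhood}, Invent. Math. {\bf 38} (1976), 89--100.

\bibitem[W]{wall} C. T. C. Wall, {\em Finiteness conditions for
CW-complexes}, Ann. of Math. {\bf 81} (1965), 56--69.

\end{thebibliography}
\end{document}
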